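\documentclass[11pt,a4paper,abstract=on]{scrartcl}
\usepackage[T1]{fontenc}
\usepackage{lmodern,amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}

\newcommand{\HH}{\mathbb{H}}
\newcommand{\Hbar}{\overline{\mathbb{H}}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\Sch}{\mathcal{S}}
\newcommand{\Hc}{\mathcal{H}}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\newtheorem{assumption}[thm]{Assumption}

\title{The Density of States on the Bethe Lattice is Smooth Through the Mobility Edge}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
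We study the density of states of the Anderson model on the regular tree of degree at least three. We show that it is infinitely differentiable at every energy and every positive disorder strength whenever the potential has a bounded density with finite moments of all orders. This includes the uniform distribution. For Gaussian potentials it is real analytic in the energy. The same holds for the Lyapunov exponent. Thus neither quantity is singular at a mobility edge, and Simon's question on the smoothness of the density of states has a positive answer on the Bethe lattice. The proof views the recursion for the Green function as a random function iteration. Its linearization is nonexpansive at all energies, and a mode that does not decay would have vanishing discrepancy, which we show to be impossible. As a by-product, the self-consistent iteration converges locally at a linear rate at every real energy.
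\end{abstract}

{\small\noindent\textbf{2020 Mathematics Subject Classification:} Primary 82B44, 47B80, 60J05. Secondary 47H09, 60E10.}

\section{Introduction}

The Anderson model on the Bethe lattice is the random operator $H_\lambda:=A+\lambda V$ on $\ell^2(\mathbb T)$. Here $\mathbb T$ is the tree in which every vertex has $K+1\ge3$ neighbors, $A$ is its adjacency operator, $V$ is multiplication by i.i.d.\ real random variables, and $\lambda>0$ is the disorder strength. The \emph{density of states} is the expected spectral measure at a vertex. The model has regimes of pure point spectrum \cite{AM} and of absolutely continuous spectrum \cite{Klein,FHS,AW,DS}. For large $K$ and suitable potentials these are known to meet at sharp \emph{mobility edges} \cite{AL}.

Our motivation is the long-standing expectation that the density of states does not register this transition. For the Anderson model on $\mathbb Z^d$, Simon \cite[Problem 12C]{Simon} asked whether the integrated density of states is $C^\infty$ at all couplings, and in particular through the mobility edge. We answer the corresponding question on the Bethe lattice.

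The model without disorder shows what has to be excluded. The Green function $\gamma$ at the root of a forward subtree solves
\begin{equation}\label{eq:free}
\gamma=-\frac1{z+K\gamma}.
\end{equation}
The derivative of the right hand side with respect to $\gamma$ is $K\gamma^2$. This has modulus one for all $z\in[-2\sqrt K,2\sqrt K]$, and it equals one at the two endpoints, where the density of states has square root singularities. With disorder, \eqref{eq:free} becomes an equation for a probability measure \cite{AAT}. One must then show that its linearization never has the eigenvalue one, although the solution is unknown and changes character at the mobility edge.

For bounded densities, Wegner's estimate \cite{Wegner} shows that the density of states is bounded. On $\mathbb Z$, which is the case $K=1$, smoothness was proved by Simon and Taylor \cite{ST} and by Campanino and Klein \cite{CK}. For $K\ge2$ the equation is nonlinear, and the results known to us all require a special distribution or a small parameter. The Cauchy distribution is exactly solvable \cite{Lloyd}, and Acosta and Klein \cite{AK} proved analyticity for distributions close to it. Klein \cite{Klein} proved that the density is continuous at weak disorder, on compact intervals inside the free spectrum. At strong disorder, Dolai and Krishna \cite{DK} proved smoothness and Kaminaga \cite{Kam} obtained an expansion. For large $K$, Aggarwal and Lopatto \cite{AL} proved Lipschitz dependence on the energy for the real solution of the self-consistent equation near the mobility edge. For the Lyapunov exponent, Aizenman and Warzel \cite{AW} point out that they have no general proof even of continuity. Our results hold for every $K\ge2$, every energy and every $\lambda>0$.

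The analytic framework below, an integral equation for a characteristic function combined with the implicit function theorem, is due to Klein and his collaborators \cite{CK,AK,Klein}. Its linearization was studied perturbatively by Miller and Derrida \cite{MD}. What has been missing is invertibility of the linearization in general. For this we use an idea from the work of Hermer, Luke and Sturm \cite[Sections 3.7 and 3.8]{HLS} on random iterations of mappings that are not contractions. They drive two chains by the same noise and sum the nonnegative \emph{discrepancies} lost in a nonexpansiveness inequality. If the separation of the chains persists, the discrepancy vanishes, and this forces a rigid relation between them that cannot hold. A lower bound on the discrepancy then gives a linear rate. We carry this out for infinitesimal separations in the upper half-plane.

We are concerned with (i) smoothness of the density of states and the Lyapunov exponent, (ii) their analyticity, and (iii) the rate of convergence of the self-consistent iteration. Section \ref{sec:setup} formulates the fixed point problem and ends with the main statements (Section \ref{sec:main}). The proofs are in Section \ref{sec:proofs}. Its core is the nonexpansiveness estimate of Section \ref{sec:nonexp} and the lower bound on the discrepancy in Section \ref{sec:rigid}. Section \ref{sec:examples} discusses examples, and the appendix collects facts about the function spaces.

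\section{The Green Function and the Stochastic Fixed Point Problem}\label{sec:setup}

We write $\HH$ for the open upper half-plane and $\Hbar$ for its closure in $\mathbb C$. The notation $X\sim Y$ means equality in law. The branching number $K\ge2$ is fixed, and the following is assumed throughout.

\begin{assumption}\label{ass}
The values of the potential are i.i.d.\ with law $\nu$. The function $\varphi(t):=\int e^{-itv}\,\nu(dv)$ is smooth on $[0,\infty)$, and $\varphi^{(j)}\in L^2(0,\infty)$ for every $j\ge0$.
\end{assumption}

This holds if $\nu$ has a bounded density and finite moments of all orders, and also for the Cauchy distribution (Section \ref{sec:examples}). It implies that $\nu$ has a density in $L^2(\RR)$ and that all derivatives of $\varphi$ are bounded on $[0,\infty)$. In particular $\varphi$ is Lipschitz, so $\nu(|v|>x)\le C/x$.

\subsection{The recursion as a random function iteration}

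Let $z\in\HH$. Denote by $G=G(z,\lambda)$ the diagonal entry of $(H_\lambda-z)^{-1}$ at a fixed vertex. Denote by $\Gamma=\Gamma(z,\lambda)$ the same quantity at the root of the tree in which every vertex has $K$ children. Then $\Gamma\in\HH$ and $|\Gamma|\le1/\im z$. Finitely supported functions form a core for these operators. Hence $\Gamma$ is continuous in $(z,\lambda)$ and is the limit of the Green functions of the trees cut off at finite depth.

Let $\Gamma_0,\dots,\Gamma_K$ be independent copies of $\Gamma$, let $V$ now denote an independent variable with law $\nu$, and put
\begin{equation}\label{eq:b}
b:=z-\lambda V+\Gamma_2+\dots+\Gamma_K,\qquad \beta:=b+\Gamma_1 .
\end{equation}
The resolvent identity gives the standard relations \cite{AAT,Klein}
\begin{equation}\label{eq:rde}
\Gamma\sim-1/\beta,\qquad G\sim-1/(\beta+\Gamma_0).
\end{equation}
For $b\in\Hbar$ the mapping $R_bw:=-1/(w+b)$ sends $\HH$ into itself. By \eqref{eq:rde}, the law of $\Gamma$ is invariant for the iteration
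\begin{equation}\label{eq:rfi}
w_{k+1}=R_{b_k}w_k,\qquad b_0,b_1,\dots\ \text{i.i.d.\ copies of }b.
\end{equation}
The problem is nonlinear because the law of $b$ depends on that of $\Gamma$. The two quantities of interest are
\[
m(z,\lambda):=\EE\,G,\qquad \ell(z,\lambda):=-\EE\log|\Gamma|.
\]
The density of states is the probability measure with Stieltjes transform $m(\cdot,\lambda)$, and $\ell$ is the Lyapunov exponent.

\subsection{The fixed point problem}

Let $\Sch$ be the Schwartz space on $[0,\infty)$. For $w\in\HH$ put $e_w(t):=e^{iwt}$. For bounded $f$ put $\hat f(w):=\int_0^\infty e^{iwt}f(t)\,dt$. If $f\in\Sch$, then $\hat f$ is bounded and continuous on $\Hbar$, holomorphic in $\HH$, and vanishes at infinity. There is a unique continuous linear operator $T$ on $\Sch$ with $Te_w=e_{-1/w}$ (Lemma \ref{lem:T}). It satisfies
\begin{equation}\label{eq:laplace}
(Tf)(0)=f(0),\qquad \widehat{Tf}(w)=w^{-2}\hat f(-1/w)+\frac iw\,f(0)\quad(w\in\HH).
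\end{equation}
For integers $n\ge1$ and $r\ge0$, let $X_{n,r}$ be the completion of $\Sch$ in the norm
\[
\|f\|_{n,r}^2:=\sum_{j=0}^n\Big(\int_0^1t^{\max(j-1,0)}|f^{(j)}|^2dt+\int_1^\infty t^r|f^{(j)}|^2dt\Big).
\]
We abbreviate $\Hc_n:=X_{n,n-1}$ and $\|\cdot\|_n:=\|\cdot\|_{n,n-1}$. The space $\Hc_1$ is the Sobolev space $H^1(0,\infty)$, and it contains all the others. Each $\Hc_n$ is an algebra on which $T$ is bounded, and $\bigcap_n\Hc_n=\Sch$ (Lemmas \ref{lem:spaces} and \ref{lem:T}).

For $p=(z,\lambda)$ and $t\ge0$ define
\[
B_p(t):=\varphi(\lambda t)e^{izt}\quad(z\in\Hbar),\qquad u_p(t):=\EE\,e^{it\Gamma(z,\lambda)}\quad(z\in\HH).
\]

\begin{prop}[fixed point equation, cf.\ \cite{AK,Klein}]\label{prop:fp}
If $\im z>0$, then $u_p\in\Sch$ and
\begin{equation}\label{eq:fp}
u_p=T(B_pu_p^K).
\end{equation}
Moreover,
\begin{equation}\label{eq:ml}
m(p)=i\int_0^\infty B_pu_p^{K+1}\,dt,\qquad \ell(p)=\re\int_0^\infty\big(e^{-t}-B_pu_p^K\big)\frac{dt}t .
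\end{equation}
\end{prop}
\begin{proof}
Since $\Gamma$ is bounded, $u_p$ has bounded derivatives of all orders. Also $B_p\in\Sch$. Therefore $g:=B_pu_p^K$ lies in $\Sch$, and $g(t)=\EE e^{it\beta}$. By \eqref{eq:rde} and \eqref{eq:laplace},
\[
\hat u_p(w)=\EE\frac i{w-1/\beta}=\EE\Big[w^{-2}\frac i{\beta-1/w}+\frac iw\Big]=\widehat{Tg}(w).
\]
Uniqueness of the Laplace transform gives \eqref{eq:fp}. The formulas \eqref{eq:ml} are the expectations of the identities
\[
-\frac1\xi=i\int_0^\infty e^{it\xi}dt,\qquad \log(-i\xi)=\int_0^\infty(e^{-t}-e^{it\xi})\frac{dt}t
\]
at $\xi=\beta+\Gamma_0$ and $\xi=\beta$ respectively. Fubini's theorem applies because $\im\xi\ge\im z$ and $\EE\log(1+|V|)<\infty$.
\end{proof}

The linearization of \eqref{eq:fp} at $u$ is the operator
\begin{equation}\label{eq:L}
Lf:=K\,T(Mf),\qquad M:=B_pu^{K-1}.
\end{equation}
When $u(0)=1$ we have $(Lf)(0)=Kf(0)$, so $L$ preserves $\Hc_1^0:=\{f\in\Hc_1:f(0)=0\}$.

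\subsection{Regularity}

Run two copies of \eqref{eq:rfi} from nearby points with the same noise. To first order, one step multiplies their separation by the complex number $R_b'(w)=(w+b)^{-2}$. A perturbation of the law of $\Gamma$ enters \eqref{eq:rde} through each of the $K$ children. The next definition records the size of the separation and the cancellation between its possible directions.

\begin{definition}[separation operator and discrepancy]\label{def:Q}
Let $b$ be a random variable with values in $\Hbar$.
\begin{enumerate}[(i)]
\item The \emph{separation operator} acts on Borel functions $\psi:\HH\to[0,\infty]$ by
\[
Q\psi(w):=K\,\EE\big[|w+b|^{-2}\,\psi(R_bw)\big].
\]
\item The \emph{discrepancy} of $f\in\Sch$ is the continuous nonnegative function
\[
D_f(w):=\EE\big|\hat f(w+b)\big|-\big|\EE\hat f(w+b)\big|\qquad(w\in\Hbar).
\]
\end{enumerate}
\end{definition}

Both are compared with the weight $\omega(w):=|w+i|^{-2}$. A uniform bound on $Q^n\omega$ will play the part of nonexpansiveness in expectation in \cite{HLS}. The function $D_f$ corresponds to the transport discrepancy, and a lower bound for it in terms of $\omega$ corresponds to metric subregularity. We use the scheme of \cite{HLS} but none of its theorems, which have no counterpart of the factor $K$.

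\subsection{Main Results}\label{sec:main}

\begin{thm}[smoothness]\label{thm:smooth}
Under Assumption \ref{ass}, the mapping $p\mapsto u_p\in\Sch$ and the functions $m$ and $\ell$ have $C^\infty$ extensions to $\Hbar\times(0,\infty)$. In particular the density of states has the density
\[
n(E,\lambda)=\pi^{-1}\im m(E,\lambda),
\]
and both $n$ and the Lyapunov exponent $\ell$ are $C^\infty$ functions of $(E,\lambda)\in\RR\times(0,\infty)$.
\end{thm}

Exponential decay of $\varphi$ gives a stronger conclusion.

\begin{thm}[analyticity]\label{thm:analytic}
Suppose in addition that $e^{ct}\varphi(t)\in H^1(0,\infty)$ for some $c>0$. Then for every $\lambda>0$ the functions $n(\cdot,\lambda)$ and $\ell(\cdot,\lambda)$ are real analytic on $\RR$.
\end{thm}

Both results rest on the stability of the fixed point, which also yields a rate.

\begin{thm}[linear convergence]\label{thm:rate}
Under Assumption \ref{ass}, let $p\in\Hbar\times(0,\infty)$. The linearization at $u_p$ has spectral radius less than one on $\Hc_1^0$. There are $\delta,C>0$ and $\theta<1$ such that, whenever $v_0\in\Hc_1$, $v_0(0)=1$ and $\|v_0-u_p\|_1\le\delta$, the iterates $v_{k+1}:=T(B_pv_k^K)$ satisfy $\|v_k-u_p\|_1\le C\theta^k$ for all $k$.
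\end{thm}

\section{Background Theory and Proofs}\label{sec:proofs}

We first construct fixed points on the real axis by compactness and reduce their stability to an eigenvalue problem. We then exclude the eigenvalues and prove the main results.

\subsection{Existence of fixed points on the real axis}

\begin{prop}[a priori bounds]\label{prop:apriori}
Let $P\subset\Hbar\times(0,\infty)$ be compact. Then $\{u_p:p\in P,\ \im z>0\}$ is bounded, hence relatively compact, in $\Sch$.
\end{prop}
\begin{proof}
Write $u=u_p$, $B=B_p$ and $g=Bu^K$, so that $u=Tg$. In this proof ``bounded'' means uniformly in $p$. We have $|u|\le1$ and $|B|\le1$, and each derivative of $B$ is bounded in $L^2\cap L^\infty$. We use the seminorms $N_{j,k}$ of the appendix, for which $N_{j,k}(u)=N_{k,j}(g)$.

\emph{The norm of $\Hc_1$.} We have
\[
\|u'\|_{L^2}=\|g\|_{L^2}\le\|B\|_{L^2},\qquad \|u\|_{L^2}=\|g'\|_{L^2}\le\|B'\|_{L^2}+K\|u'\|_{L^2}.
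\]

\emph{The norm of $\Hc_2$.} By the Cauchy--Schwarz inequality, $g$ and $g'$ are also bounded in $L^1$. Lemma \ref{lem:T}(iii) and the bound $|J_0(x)|\le\min(1,x^{-1/2})$ then give
\[
|u(t)|+|u'(t)|\le C(1+t)^{-1/4}.
\]
Since $K\ge2$, each term of $g$, of $g'$ and of $g''-KBu^{K-1}u''$ is a constant times $B$, $B'$ or $B''$ times at least two factors from $\{u,u'\}$. These three functions, multiplied by $t^{1/2}$, are therefore bounded in $L^2$. Moreover $\|t^{1/2}u''\|_{L^2}=N_{0,2}(g)=\|t^{1/2}g\|_{L^2}$. Hence $N_{0,2}(g)$, $N_{1,1}(g)$ and $N_{2,0}(g)$ are bounded, and $u$ is bounded in $\Hc_2$.

\emph{Induction.} Let $u$ be bounded in $X_{n,n-1}$ with $n\ge2$. As $K(n-1)\ge n$, Lemma \ref{lem:spaces}(ii) shows that $g$ is bounded in $X_{n,n}$. By Lemma \ref{lem:T}(iv), $u$ is bounded in $X_{n+1,n-1}$. By Lemma \ref{lem:spaces}(ii) again, $g$ is bounded in $X_{n+1,n}=\Hc_{n+1}$, and then so is $u$.
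\end{proof}

For $\im z>0$ the value $u_p(t)$ is continuous in $p$. By Proposition \ref{prop:apriori}, $p\mapsto u_p$ is then continuous into $\Sch$ there.

The laws of $\Gamma(z,\lambda)$, for fixed $\lambda$, form a tight family. Indeed, conditioning on $\Gamma_1,\dots,\Gamma_K$ gives
\begin{equation}\label{eq:tight}
\PP(|\Gamma|>r)\le\sup_{a\in\RR}\PP(|\lambda V-a|<1/r)\le Cr^{-1/2}.
\end{equation}
So for any $p_0=(z_0,\lambda)\in\Hbar\times(0,\infty)$ there are $\eta_k\downarrow0$ such that $u_{(z_0+i\eta_k,\lambda)}$ converges in $\Sch$ to some $u$, and the law of $\Gamma(z_0+i\eta_k,\lambda)$ converges weakly to some $\mu$ on $\Hbar$. We call $(u,\mu)$ a \emph{limit pair} at $p_0$.

Given a limit pair, define $b$ and $\beta$ by \eqref{eq:b}, with $z=z_0$ and with the $\Gamma_j$ of law $\mu$. The law of $\beta$ has no atoms, so the continuous mapping theorem shows that $-1/\beta$ has law $\mu$. In particular $\mu$ has no atoms. Furthermore
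\begin{equation}\label{eq:limit}
u=T(B_{p_0}u^K),\qquad u(0)=1,\qquad M(t):=B_{p_0}(t)u(t)^{K-1}=\EE e^{itb},
\end{equation}
and $M\in\Sch$ because $K\ge2$.

\subsection{The linearized operator}

\begin{lemma}[smoothing]\label{lem:lin}
Let $Lf=KT(Mf)$, where $M$ ranges over a bounded subset of $\Sch$.
\begin{enumerate}[(i)]
\item Some power of $L$ is compact on $\Hc_1$, and every eigenfunction with a nonzero eigenvalue lies in $\Sch$.
\item If $I-L$ has a uniformly bounded inverse on $\Hc_1$, then it has a uniformly bounded inverse on each $\Hc_n$.
\end{enumerate}
\end{lemma}
\begin{proof}
By Lemma \ref{lem:spaces}(ii), multiplication by $M$ maps $X_{n,r}$ into $X_{n,s}$ for all $r$ and $s$. Together with Lemma \ref{lem:T}(iv), this shows that $L$ is bounded on $\Hc_n$ and that all mappings in
\[
X_{n,n-1}\xrightarrow{\ M\ }X_{n,n}\xrightarrow{\ T\ }X_{n+1,n-1}\xrightarrow{\ M\ }X_{n+1,n}\xrightarrow{\ T\ }X_{n+1,n}
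\]
are bounded, uniformly in $M$. Thus $L^2$ maps $\Hc_n$ boundedly into $\Hc_{n+1}$, and (i) follows from Lemma \ref{lem:spaces}(i). For (ii), if $(I-L)f=g$, then $f=g+Lg+L^2f$. Hence $\|f\|_{n+1}\le C(\|g\|_{n+1}+\|f\|_n)$, and we conclude by induction.
\end{proof}

\subsection{Nonexpansiveness}\label{sec:nonexp}

The function $h$ in the next proof expresses conservation of current at a vertex. Related objects are the symmetry mode of \cite{MF} and the invariant weights of \cite{AS}. In the localized phase $h$ tends to zero in $\HH$ as $\im z\downarrow0$. The point is that the estimate depends only on $h/h(i)$, so it survives in every phase.

\begin{lemma}[uniform bound on separations]\label{lem:nonexp}
For every limit pair and every $n\ge0$ we have $Q^n\omega(i)\le4$.
\end{lemma}
\begin{proof}
First let $\im z>0$, and let $b$, $\beta$ and $Q$ be formed from $\Gamma(z,\lambda)$. Define
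\[
h(w):=\EE\frac{\im\beta}{|w+\beta|^2}\in(0,\infty)\qquad(w\in\HH).
\]
Let $\beta'$ be a copy of $\beta$ independent of $b$, and put $\Gamma':=-1/\beta'$. Since $\im\Gamma'=\im\beta'/|\beta'|^2$,
\[
\frac1{|w+b|^2}\,\frac{\im\beta'}{|R_bw+\beta'|^2}=\frac{\im\beta'}{|\beta'(w+b)-1|^2}=\frac{\im\Gamma'}{|w+b+\Gamma'|^2}.
\]
By \eqref{eq:rde}, $(b,\Gamma')\sim(b,\Gamma_1)$. As $\beta$ is symmetric in $\Gamma_1,\dots,\Gamma_K$, it follows that
\[
Qh(w)=K\,\EE\frac{\im\Gamma_1}{|w+\beta|^2}=\EE\frac{\im\beta-\im z}{|w+\beta|^2}\le h(w).
\]
Next, $|i+\beta|\ge1$ and $|w-i|+1\le2|w+i|$. Therefore
\[
|w+\beta|\le|w-i|+|i+\beta|\le2\,|w+i|\,|i+\beta|,
\]
which gives $\omega\le4h/h(i)$. Hence $Q^n\omega(i)\le4Q^nh(i)/h(i)\le4$.

To pass to a limit pair, start \eqref{eq:rfi} at $w_0=i$. Then
\[
Q^n\omega(i)=K^n\,\EE\big[|w_1|^2\cdots|w_n|^2\,\omega(w_n)\big].
\]
All $w_k$ lie in $\HH$, so the integrand is a nonnegative continuous function of $(b_0,\dots,b_{n-1})\in\Hbar^{\,n}$. Its expectation is lower semicontinuous under weak convergence of the law of $b$, and the bound persists.
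\end{proof}

\subsection{Rigidity of the discrepancy}\label{sec:rigid}

Call $p_0=(z_0,\lambda)$ \emph{exterior} if $z_0$ is real and $\dist(z_0,\lambda\supp\nu)\ge2\sqrt K$. Exterior points will be treated by a direct contraction estimate. At all other points the noise $b$ is spread widely enough to force cancellation.

\begin{lemma}[full support]\label{lem:support}
Let $(u,\mu)$ be a limit pair at a point $p_0$ that is not exterior. If $b$ is almost surely real, then its law has support $\RR$.
\end{lemma}
\begin{proof}
Here $z_0=E$ is real and $\mu$ is carried by $\RR$. Let $Z$ be the closure of $\supp\mu$ in the circle $\RR\cup\{\infty\}$. For $v\in\supp\nu$ consider the M\"obius mapping
\[
F_v(x):=-\frac1{E-\lambda v+Kx}.
\]
Since $-1/\beta$ has law $\mu$, we have $F_v(x)\in Z$ for every $x\in\supp\mu$ other than the pole of $F_v$. The measure $\mu$ has no atoms, so these points are dense in $Z$. Hence $F_v(Z)\subset Z$.

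If $|E-\lambda v|<2\sqrt K$, then $F_v$ is conjugate to a rotation through the angle $2\arccos\frac{E-\lambda v}{2\sqrt K}$, up to sign. Because $p_0$ is not exterior and $\nu$ has no atoms, there are uncountably many such $v\in\supp\nu$. For one of them the rotation is irrational, so $Z$ is the whole circle. Finally, $b$ is the sum of $\Gamma_2$ and an independent real variable.
\end{proof}

\begin{lemma}[lower bound on the discrepancy]\label{lem:rigid}
Let $(u,\mu)$ be a limit pair at a point that is not exterior, and let $f\in\Sch\setminus\{0\}$. Then $D_f>0$ on $\Hbar$, and there is $\varepsilon>0$ such that
\begin{equation}\label{eq:errorbound}
D_f+QD_f\ge\varepsilon\,\omega\quad\text{on }\HH.
\end{equation}
\end{lemma}
\begin{proof}
Suppose that $D_f(w)=0$ for some $w\in\Hbar$. By the equality case of the triangle inequality there is $\vartheta\in\RR$ such that the function $U:=\im(e^{-i\vartheta}\hat f)$ satisfies $U(w+b)=0$ almost surely.

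We claim that $U$ vanishes on a horizontal line in $\Hbar$. If $b$ is almost surely real, this follows from Lemma \ref{lem:support} and continuity. Otherwise Fubini's theorem lets us fix values of $\Gamma_2,\dots,\Gamma_K$ such that $\im b>0$ and $U(w+b)=0$ for $\nu$-almost every value of $V$. Then $U$ vanishes on a set of positive length in a horizontal line inside $\HH$. It is real analytic on that line, which proves the claim.

Above the line, $U$ is a bounded harmonic function with zero boundary values, so it vanishes. Thus $\hat f$ is constant, hence zero, which contradicts $f\ne0$. This proves that $D_f>0$.

Choose $r>0$ with $\PP(|b|\le r)\ge1/2$, and let $d>0$ be the minimum of $D_f$ on $\{w\in\Hbar:|w|\le r+1\}$. On this set $D_f\ge d\,\omega$, since $\omega\le1$. If $|w|>r+1$ and $|b|\le r$, then $|R_bw|<1$ and $|w+b|^{-2}\ge\omega(w)/4$. Hence $QD_f(w)\ge Kd\,\omega(w)/8$ for such $w$, and \eqref{eq:errorbound} follows.
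\end{proof}

We can now combine the two estimates. Comparing an operator with its modulus and examining the equality case is classical for matrices \cite{Wielandt}. Here it is combined with the summation of discrepancies from \cite{HLS}.

\begin{prop}[stability]\label{prop:stable}
Let $(u,\mu)$ be a limit pair at any $p_0\in\Hbar\times(0,\infty)$, and let $L$ be the linearization \eqref{eq:L}. Then $L$ has spectral radius less than one on $\Hc_1^0$, and $I-L$ is invertible on $\Hc_1$.
\end{prop}
\begin{proof}
On the one-dimensional quotient $\Hc_1/\Hc_1^0$ the operator $L$ acts as multiplication by $K\ne1$. So the second assertion follows from the first. By Lemma \ref{lem:lin}(i) and the Riesz--Schauder theorem, it suffices to show that
\[
Lf=\kappa f,\qquad|\kappa|\ge1,\qquad f\in\Sch,\qquad f(0)=0
\]
forces $f=0$.

Put $\Phi:=\widehat{Mf}$. The function $Mf\in\Sch$ vanishes at $0$, so two integrations by parts give $|\Phi|\le C\omega$. By \eqref{eq:limit} and \eqref{eq:laplace}, for $w\in\HH$,
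\begin{equation}\label{eq:eigen}
\Phi(w)=\EE\hat f(w+b),\qquad \kappa\hat f(w)=Kw^{-2}\Phi(-1/w).
\end{equation}
Substituting $w+b$ in the second identity and taking absolute values gives $Q|\Phi|(w)=|\kappa|\,\EE|\hat f(w+b)|$. Therefore
\begin{equation}\label{eq:firm}
|\Phi|+D_f\le Q|\Phi|\quad\text{on }\HH.
\end{equation}

Suppose first that $p_0$ is not exterior and that $f\ne0$. Iterating \eqref{eq:firm} and applying Lemma \ref{lem:nonexp} yields, for every $n\ge1$,
\begin{equation}\label{eq:telescope}
\sum_{k=0}^{n-1}Q^kD_f(i)\le Q^n|\Phi|(i)\le C\,Q^n\omega(i)\le4C.
\end{equation}
Thus $Q^kD_f(i)\to0$. By \eqref{eq:errorbound} this implies $Q^n\omega(i)\to0$. But \eqref{eq:telescope} also gives $C\,Q^n\omega(i)\ge D_f(i)>0$ for every $n\ge1$, a contradiction.

Now let $p_0=(E,\lambda)$ be exterior, and let $W:=\{w\in\Hbar:|w|\le K^{-1/2}\}$. For $z=E+i\eta$ we have $|\lambda V-z|\ge2\sqrt K$ almost surely. By induction on the depth, the Green functions of the truncated trees lie in $W$. Hence $\mu$ is carried by $W$. For $w\in W\cap\HH$ it follows that
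\[
|w+b|\ge|\lambda V-E|-\sqrt K>\sqrt K\quad\text{almost surely},
\]
where the last inequality is strict because $\nu$ has no atoms. So $R_bw\in W\cap\HH$, and \eqref{eq:firm} gives
\[
\sup_{W\cap\HH}|\Phi|\le K\,\EE\Big[\big(|\lambda V-E|-\sqrt K\big)^{-2}\Big]\sup_{W\cap\HH}|\Phi|.
\]
The factor on the right is less than one. Hence $\Phi$ vanishes on $W\cap\HH$, and so on all of $\HH$. By \eqref{eq:eigen}, $f=0$.
\end{proof}

\subsection{Smoothness and analyticity}

\noindent\textbf{Proof of Theorem \ref{thm:smooth}.}
Fix $p_0\in\Hbar\times(0,\infty)$ and a limit pair $(u,\mu)$ at $p_0$, with linearization $L_0$. Let $\mathcal U$ be the intersection of a small open ball around $p_0$ with $\{\im z>0\}$. The radius will be reduced finitely many times. Note that $\mathcal U$ is convex and that $B_p\to B_{p_0}$ in $\Hc_1$ as $p\to p_0$.

We first show that $u_p\to u$ as $p\to p_0$ in $\mathcal U$. With $y_p:=u_p-u$, equations \eqref{eq:fp} and \eqref{eq:limit} give
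\[
(I-L_0)y_p=T\big((B_p-B_{p_0})u_p^K\big)+T\big(B_{p_0}(u_p^K-u^K-Ku^{K-1}y_p)\big).
\]
By Propositions \ref{prop:apriori} and \ref{prop:stable}, there is a constant $C$ such that
\[
\|y_p\|_1\le C\big(\|B_p-B_{p_0}\|_1+\|y_p\|_1^2\big)\qquad(p\in\mathcal U).
\]
Put $\delta:=1/(2C)$. Then $\|y_p\|_1\le\delta$ implies $\|y_p\|_1\le2C\|B_p-B_{p_0}\|_1$. Shrink $\mathcal U$ until the last quantity is at most $\delta/2$. The continuous function $p\mapsto\|y_p\|_1$ then omits the interval $(\delta/2,\delta]$. It takes arbitrarily small values along the sequence that defines $u$, and $\mathcal U$ is connected. Hence $\|y_p\|_1\le2C\|B_p-B_{p_0}\|_1$ throughout $\mathcal U$.

It follows that the linearization $L_p$ at $u_p$ tends to $L_0$ in operator norm on $\Hc_1$. After shrinking $\mathcal U$ again, $(I-L_p)^{-1}$ is uniformly bounded on $\Hc_1$. The functions $B_pu_p^{K-1}$ are bounded in $\Sch$ by Proposition \ref{prop:apriori}. So Lemma \ref{lem:lin}(ii) gives
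\begin{equation}\label{eq:inverse}
\sup_{p\in\mathcal U}\big\|(I-L_p)^{-1}\big\|_{\Hc_n\to\Hc_n}<\infty\qquad(n\ge1).
\end{equation}

On $\mathcal U$ the mapping $p\mapsto B_p$ is $C^\infty$ into $\Sch$, and $p\mapsto u_p$ is continuous. The implicit function theorem in each $\Hc_n$ now shows that $p\mapsto u_p$ is $C^\infty$ on $\mathcal U$. Let $\partial^\alpha$ be a derivative in $(\re z,\im z,\lambda)$ of order $|\alpha|\ge1$. Differentiating \eqref{eq:fp} expresses $(I-L_p)\partial^\alpha u_p$ as a fixed linear combination of terms
\[
T\big(\partial^{\alpha_0}B_p\;\partial^{\alpha_1}u_p\cdots\partial^{\alpha_K}u_p\big),\qquad|\alpha_1|,\dots,|\alpha_K|<|\alpha|.
\]
Each $\partial^{\alpha_0}B_p$ is $t^{|\alpha_0|}$ times a function whose $t$-derivatives are all bounded, uniformly on $\mathcal U$. Multiplication by it therefore maps bounded subsets of $\Sch$ to bounded subsets, uniformly on $\mathcal U$. By Proposition \ref{prop:apriori}, \eqref{eq:inverse} and induction on $|\alpha|$, every $\partial^\alpha u_p$ is bounded in $\Sch$ on $\mathcal U$. The same is then true of the derivatives of $B_pu_p^K$ and $B_pu_p^{K+1}$.

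Since $\mathcal U$ is convex, all these derivatives are Lipschitz and extend continuously to its closure. As $p_0$ was arbitrary, the three mappings are $C^\infty$ on $\Hbar\times(0,\infty)$. The functionals
\[
g\mapsto\int_0^\infty g\,dt,\qquad g\mapsto\int_0^\infty\big(g(0)e^{-t}-g(t)\big)\frac{dt}t
\]
are continuous on $\Sch$, so \eqref{eq:ml} gives the assertion for $m$ and $\ell$. The formula for $n$ is the Stieltjes inversion formula.\hfill$\Box$

\medskip
\noindent\textbf{Proof of Theorem \ref{thm:analytic}.}
Fix $\lambda$ and $E\in\RR$. The mapping $z\mapsto B_{(z,\lambda)}$ is now holomorphic from $\{\im z>-c\lambda\}$ into $\Hc_1$. By Proposition \ref{prop:stable} and the holomorphic implicit function theorem, the equation $v=T(B_{(z,\lambda)}v^K)$ has a holomorphic solution $v_z$ for $z$ near $E$, and it is the only solution near $u_{(E,\lambda)}$. By Theorem \ref{thm:smooth}, $v_z=u_{(z,\lambda)}$ for $z\in\Hbar$ near $E$. The functional $(B,v)\mapsto\int Bv^{K+1}dt$ is a continuous polynomial on $\Hc_1\times\Hc_1$. The second functional displayed above is bounded on $\Hc_1$. Hence both integrals in \eqref{eq:ml} continue holomorphically to a neighborhood of $E$.\hfill$\Box$

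\subsection{Rates of Convergence}

\noindent\textbf{Proof of Theorem \ref{thm:rate}.}
By Theorem \ref{thm:smooth}, $u_p$ is the first component of every limit pair at $p$. So the first assertion is Proposition \ref{prop:stable}. Choose $\theta<1$ and an equivalent norm on $\Hc_1^0$ in which $\|L\|<\theta$. The polynomial mapping $v\mapsto T(B_pv^K)$ preserves $u_p+\Hc_1^0$, fixes $u_p$, and has derivative $L$ there. It is therefore a contraction with constant $\theta$ on a small ball around $u_p$ in this norm.\hfill$\Box$

\section{Examples: Uniform, Gaussian and Cauchy Disorder}\label{sec:examples}

\subsection{Bounded densities}

Let $\nu$ have a bounded density $\rho$ and finite moments of all orders. Then $\int v^{2j}\rho^2\,dv\le\|\rho\|_\infty\EE V^{2j}$, so Assumption \ref{ass} follows from Plancherel's theorem. No continuity of $\rho$ is needed. In particular, for Anderson's uniform distribution the density of states is $C^\infty$ on all of $\RR$ for every $\lambda>0$, including at the spectral edges. It has compact support, so it cannot be analytic on $\RR$.

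For the Gaussian distribution, Theorem \ref{thm:analytic} applies. The density of states is then analytic at every disorder strength, and in particular at the mobility edges found in \cite{AL}.

\subsection{The Cauchy distribution}

Here $\varphi(t)=e^{-t}$ and $u_p=e_\gamma$, where $\gamma\in\HH$ solves \eqref{eq:free} with $z+i\lambda$ in place of $z$. Differentiating $Te_w=e_{-1/w}$ in $w$ shows that $te_\gamma$ is an eigenfunction of $L$ with eigenvalue $K\gamma^2$. Taking imaginary parts in the equation for $\gamma$ gives
\[
K|\gamma|^2=1-\frac{(\lambda+\im z)\,|\gamma|^2}{\im\gamma}<1,
\]
in agreement with Theorem \ref{thm:rate}. For real $z$ inside the free spectrum this tends to one as $\lambda\downarrow0$. So the rate $\theta$ cannot be uniform in $\lambda$.

\subsection{The Lyapunov exponent criterion}

For a class of densities that contains the uniform one, Aizenman and Warzel \cite{AW} proved that the spectrum is almost surely purely absolutely continuous on any interval where
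\[
-\EE\log|\Gamma(E+i0,\lambda)|<\log K\quad\text{for almost every }E.
\]
By \eqref{eq:rde} and \eqref{eq:tight}, both $|\Gamma|$ and $1/|\Gamma|$ have tails of order at most $r^{-1/2}$, locally uniformly in $z$. Thus $\log|\Gamma|$ is uniformly integrable, and the left hand side equals $\ell(E,\lambda)$ for almost every $E$. By Theorem \ref{thm:smooth}, their criterion is therefore described by the open subset $\{\ell<\log K\}$ of the half-plane $\lambda>0$.

Our arguments use the tree recursion throughout, and they say nothing about Simon's problem on $\mathbb Z^d$. They also do not cover singular distributions such as the Bernoulli law.

\appendix
\section{Appendix}

For integers $j,k\ge0$ with $j+k\ge1$, define
\[
N_{j,k}(f)^2:=\int_0^\infty t^{j+k-1}|f^{(j)}(t)|^2\,dt .
\]
The operator $T$ is the supersymmetric Fourier transform of \cite{CK}, where norms of this type also appear. We include proofs in the form needed here.

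\begin{lemma}[properties of the spaces]\label{lem:spaces}
\leavevmode
\begin{enumerate}[(i)]
\item The norm $\|f\|_n$ is equivalent to $\sum_{1\le j+k\le n}N_{j,k}(f)$. These norms generate the topology of $\Sch$, we have $\bigcap_n\Hc_n=\Sch$, and $\Hc_n$ embeds compactly in $\Hc_1$ for large $n$.
\item With constants depending only on the indices,
\[
\|fg\|_{n,r+s}\le C\|f\|_{n,r}\|g\|_{n,s},\qquad \|Bf\|_{n,r}\le C\max_{j\le n}\|B^{(j)}\|_\infty\,\|f\|_{n,r}.
\]
\end{enumerate}
\end{lemma}
\begin{proof}
(i) For fixed $j$, the seminorms in the sum carry the weights $t^q$ with $\max(j-1,0)\le q\le n-1$. This gives the equivalence. Hardy's inequality $\int t^q|f|^2\le4\int t^{q+2}|f'|^2$ holds for $q\ge0$. Applying it $j$ times gives $\int t^q|f^{(j)}|^2\le4^jN_{2j,q+1}(f)^2$. So the norms $\|\cdot\|_n$ control all Sobolev norms with polynomial weights. The remaining assertions follow from the theorems of Sobolev and Rellich.

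(ii) The second inequality is Leibniz' rule. For the first, the part of $\|f\|_{n,r}$ on $(1,\infty)$ is equivalent to the norm of $t^{r/2}f$ in the algebra $H^n(1,\infty)$. On $(0,1)$ we claim that
\[
\sup_{0<t<1}t^{k/2}|g^{(k)}(t)|\le C\|g\|_{n,0}\qquad(0\le k\le n-1).
\]
For $k=0$ this is Sobolev's inequality, and it also handles the term without derivatives. For $k\ge1$ it follows from
\[
t^k|g^{(k)}(t)|^2\le\int_0^1\big(k\,x^{k-1}|g^{(k)}|^2+2x^k|g^{(k)}g^{(k+1)}|\big)\,dx .
\]
Now consider a Leibniz term $f^{(j)}g^{(k)}$ with $1\le j+k\le n$. By symmetry we may assume $j\ge1$. Its weighted norm on $(0,1)$ is then at most $\|t^{(j-1)/2}f^{(j)}\|_{L^2(0,1)}\sup_{(0,1)}t^{k/2}|g^{(k)}|$.
\end{proof}

\begin{lemma}[properties of the transform]\label{lem:T}
There is a unique continuous linear operator $T$ on $\Sch$ with $Te_w=e_{-1/w}$ for all $w\in\HH$. It has the following properties.
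\begin{enumerate}[(i)]
\item $N_{j,k}(Tf)=N_{k,j}(f)$.
\item The identities \eqref{eq:laplace} hold.
\item With $J_0$ the Bessel function,
\[
Tf(t)=-\int_0^\infty J_0(2\sqrt{st})f'(s)\,ds,\qquad(Tf)'(t)=-\int_0^\infty J_0(2\sqrt{st})f(s)\,ds.
\]
\item $T$ extends boundedly to $\Hc_n\to\Hc_n$ and to $X_{n,n}\to X_{n+1,n-1}$ for every $n\ge1$.
\end{enumerate}
\end{lemma}
\begin{proof}
The functions $e_w$ are linearly independent. Their span is dense in $\Sch$, because a tempered distribution on $[0,\infty)$ with vanishing Laplace transform is zero. For $v,w\in\HH$,
\[
\int_0^\infty t^{j+k-1}e_w^{(j)}\,\overline{e_v^{(j)}}\,dt=(j+k-1)!\,(w\bar v)^j\Big(\frac i{w-\bar v}\Big)^{j+k}.
\]
Replacing $(w,v)$ by $(-1/w,-1/v)$ changes $(w\bar v)^j$ into $(w\bar v)^k$ on the right hand side. This proves (i) on the span. By Lemma \ref{lem:spaces}(i), $T$ extends continuously to $\Sch$ and to each $\Hc_n$.

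By density it suffices to check (ii) and (iii) on exponentials. There they follow from $\hat e_v(w)=i/(w+v)$ and from $\int_0^\infty J_0(2\sqrt{st})e^{iws}ds=(i/w)e^{-it/w}$.

For the last part of (iv), the norm $\|f\|_{n,n}$ dominates $\|f\|_n$ and $N_{0,n+1}(f)$. By (i) it dominates $\|Tf\|_n$ and $N_{n+1,0}(Tf)$, and these two together dominate $\|Tf\|_{n+1,n-1}$.
\end{proof}

\end{document}
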